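\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,parskip,hyperref}
\usepackage[a4paper]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{thm*}{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cox}{cox}

\begin{document}

\title{Rigidity of homomorphisms between Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
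\maketitle

\begin{abstract}
Let $\OO$ be the ring of integers of a finite extension of $\Qp$, and $G$ a torsion-free compact $p$-adic analytic group with simple Lie algebra. We prove that every endomorphism of the Iwasawa algebra $\OO G$ either is an automorphism or has image $\OO$. This is a special case of a superrigidity theorem. If $G$ has semisimple Lie algebra, $H$ is torsion-free, and the Coxeter numbers of $G$ exceed an explicit integer attached to $H$, then every algebra homomorphism $\OO G\to\OO H$ comes from a group homomorphism $G\to H$, up to a character and an inner automorphism. The proof compares two calculations in cyclic cohomology, one for each group, and then applies Weiss's theorem on permutation lattices.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\OO$ be the ring of integers of a finite extension of $\Qp$. The \emph{Iwasawa algebra} of a compact $p$-adic analytic group $G$ is the completed group ring
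$$\OO G=\varprojlim_U\ \OO[G/U],$$
where $U$ runs over the open normal subgroups of $G$. We refer to \cite{AB,DDMS} for background, and write $\varepsilon:\OO G\to\OO$ for the augmentation.

\textbf{In what follows, $G$ and $H$ are compact $p$-adic analytic groups with $\Qp$-Lie algebras $\g$ and $\h$. The prime $p$ is arbitrary, and algebra homomorphisms are unital.}

A recurring question about these rings is how much of their structure is forced to come from the group. Working modulo $p$, Woods \cite[Theorems A and B]{woods} maps an Iwasawa algebra onto a matrix ring over a second, possibly twisted, Iwasawa algebra. In the untwisted case his map sends a group element to a group element multiplied by a constant matrix, and this shape is what lets him transport group-theoretic properties of ideals. Here we ask, over $\OO$, whether \emph{every} homomorphism between Iwasawa algebras must have such a shape.

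For finite $p$-groups the question was answered by Roggenkamp and Scott \cite{RS} and by Weiss \cite{weiss}: a finite $p$-group of units of augmentation $1$ in the group ring of a finite $p$-group $P$ is conjugate to a subgroup of $P$. Weiss deduced this from the following result, which we will also use.

\begin{thm*}[Weiss \cite{weiss}; see {\cite[Theorem 1.1]{MSZ}} for general $\OO$]
Let $\Pi$ be a finite $p$-group with a normal subgroup $N$, and let $M$ be a finitely generated $\OO\Pi$-lattice. If $M$ is free over $\OO N$ and $M^N$ is a permutation $\OO\Pi$-lattice, then $M$ is a permutation $\OO\Pi$-lattice.\qed
\end{thm*}

This does not settle the question for Iwasawa algebras. The group $\OO[H/U]^\times$ is itself a $p$-adic analytic group, usually of large dimension, and a homomorphism $G\to(\OO H)^\times$ has no evident reason to have finite image in it. Weiss's theorem says nothing about infinite groups of units, and its conclusion is false for them. The work of this paper is to show that, for semisimple $G$, finiteness is forced by the existence of the whole tower of quotients $H/U$.

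Our first result answers, for Iwasawa algebras, the question that Dixmier \cite{dixmier} asked about endomorphisms of the Weyl algebra.

\begin{letterthm}
Suppose that $G$ is torsion-free and $\g$ is simple. Then every $\OO$-algebra endomorphism of $\OO G$ either is an automorphism or has image $\OO$.
\end{letterthm}

To compare two different groups we need two integers. For semisimple $\g$, let $\cox(\g)\geq2$ be the least Coxeter number of a simple factor of $\g\otimes\overline{\mathbb{Q}}_p$. For arbitrary $\h$, we define an integer $r(\h)\geq1$ in Definition \ref{defn:r}. The inequality $\cox(\g)>r(\h)$ holds in each of the following cases, by Lemma \ref{lem:r}:
\begin{itemize}
\item $\h$ is reductive, and the dual Coxeter numbers of its simple factors over $\overline{\mathbb{Q}}_p$ are at most $\cox(\g)$; this includes the case where $\h=\g$ is simple;
\item $\g$ is any semisimple algebra, and $H$ is open in $GL_2(F)$ for a finite extension $F/\Qp$, or in the multiplicative group of a finite-dimensional $\Qp$-division algebra;
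\item $\h$ is arbitrary, of dimension at most $2\cox(\g)-2$.
\end{itemize}

\textbf{In Theorems B, C and D we assume that $\g$ is semisimple, that $H$ is torsion-free, and that $\cox(\g)>r(\h)$.}

\begin{letterthm}
Let $\varphi:\OO G\to\OO H$ be an $\OO$-algebra homomorphism. Then there exist a continuous homomorphism $\alpha:G\to H$, a character $\chi:G\to\OO^\times$ of finite order and a unit $w\in\OO H$ such that
$$\varphi(g)=\chi(g)\,w\,\alpha(g)\,w^{-1}\qquad\text{for all }g\in G.$$
The kernel of $\varphi$ is generated by the elements $g-\chi(g)$ with $g\in\ker\alpha$. In particular, $\OO G$ embeds in $\OO H$ if and only if $G$ is isomorphic to a closed subgroup of $H$.
\end{letterthm}

Nothing is assumed about $\varphi$, not even continuity. Some hypotheses on the groups are needed, however. If $G=\Zp$, then a generator may be sent to any unit congruent to $1$ modulo the radical. If $H$ is a non-abelian finite $p$-group and $\OO$ is large enough, then $(\OO H)^\times$ contains an open subgroup of $SL_2(\Zp)$.

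There is also a version for matrix rings. In the language of bimodules, it says that the $(\OO G,\OO H)$-bimodule $(\OO H)^n$ is virtually a permutation module.

\begin{letterthm}
Let $\rho:G\to GL_n(\OO H)$ be a continuous homomorphism such that $\varepsilon\rho:G\to GL_n(\OO)$ has open kernel $G_0$. Then there exist continuous homomorphisms $\alpha_1,\dots,\alpha_n:G_0\to H$ and a matrix $w\in GL_n(\OO H)$ such that
$$w^{-1}\rho(g)\,w=\mathrm{diag}\big(\alpha_1(g),\dots,\alpha_n(g)\big)\qquad\text{for all }g\in G_0.$$
\end{letterthm}

The condition on $\varepsilon\rho$ is automatic when $\g\otimes\overline{\mathbb{Q}}_p$ has no non-trivial representation of dimension $n$. Theorems A--C all rest on the next statement.

\begin{letterthm}
Let $\rho:G\to GL_n(\OO H)$ be a continuous homomorphism. If $G$ has finite image in $GL_n(\OO)$, then it has finite image in $GL_n(\OO[H/U])$ for every open normal subgroup $U$ of $H$.
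\end{letterthm}

Clozel \cite{clozel} has studied a base change map for pro-$p$ Iwahori subgroups of $GL_2$, which turns out to be defined on rigid-analytic distribution algebras rather than on Iwasawa algebras. Theorem B shows that neither base change nor the Jacquet--Langlands correspondence can be induced by a homomorphism of Iwasawa algebras, in any rank.

\begin{letterthm}
Let $n\geq2$, let $F/\Qp$ be a finite extension, and let $D$ be a central division algebra of degree $n$ over $F$. Let $G$ and $H$ be compact open subgroups, with $H$ torsion-free, of either
\begin{itemize}
\item[(i)] $SL_n(F)$ and $GL_n(\Qp)$ respectively, where $F\neq\Qp$; or
\item[(ii)] $SL_n(F)$ and $SL_1(D)$, in either order.
\end{itemize}
Then every $\OO$-algebra homomorphism $\OO G\to\OO H$ has image $\OO$.
\end{letterthm}

We outline the proof of Theorem D. Let $\theta$ be the regular character of $H/U$ minus its degree. It vanishes near $1\in H$, and in \S\ref{sec:nilp} we show that it is therefore killed by the $r(\h)$-th power of Connes's periodicity operator. This property survives pullback along the derivative of $\rho$, giving a trace on the enveloping algebra of $\g$. In \S\ref{sec:env} we show that a trace on the enveloping algebra which is killed by fewer than $\cox(\g)$ applications of the periodicity operator vanishes on all powers of Kostant's cyclic elements. These elements must then act as zero at level $H/U$, and hence so must $\g$.

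The idea of killing traces by nilpotence of the periodicity operator is Eckmann's \cite{eckmann}, from his work on the Bass conjecture for discrete groups. It relies on Burghelea's description of that operator as an Euler class \cite{burghelea}; see also \cite{ji}. Our bound on the order of nilpotence uses an invariant $1$-form, as in the localisation argument of Berline and Vergne \cite{BV}, and a van Est double complex. Lemma \ref{lem:kassel} is a form of a theorem of Kassel \cite{kassel}, and Proposition \ref{propn:vanish} is modelled on Cartan's transgression argument \cite{cartan}. We prove all of these in the forms that we need.

Two questions are left open. We do not know whether the inequality $\cox(\g)>r(\h)$ can be dropped: for example, we do not treat $\g=\mathfrak{sl}_2(\Qp)$ and $\h=\mathfrak{sl}_3(\Qp)$. The method also needs characteristic zero, and gives no information about homomorphisms of mod-$p$ Iwasawa algebras that do not lift.

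\section{Preliminaries}

\subsection{Completed group rings and distributions}

A torsion-free compact $p$-adic analytic group $H$ is pro-$p$, so $\OO H$ is local. The power $h^a$ is then defined for all $h\in H$ and $a\in\Zp$, and is locally analytic in $(h,a)$. The logarithm $\log:H\to\h$ is locally analytic, commutes with conjugation, and vanishes only at $1$.

\begin{lem}\label{lem:cts}
If $H$ is torsion-free, then every $\OO$-algebra homomorphism $\varphi:\OO G\to\OO H$ is continuous.
\end{lem}

\begin{proof}
The composite of $\varphi$ with the map from $\OO H$ to its residue field is surjective, so it kills the Jacobson radical of $\OO G$. Thus $\varphi$ maps radical into radical, and both rings carry the radical-adic topology.
\end{proof}

Let $K$ be a finite extension of $\Qp$ containing $\OO$, and let $H$ be any compact $p$-adic analytic group. We recall the Banach algebras $D_s=D_s(H,K)$ of Schneider and Teitelbaum \cite[\S\S4--5]{ST}, for $s\in p^{\mathbb{Q}}$ less than and close to $1$. Choose a small open normal uniform subgroup with ordered basis $h_1,\dots,h_d$, and coset representatives $\gamma_i$ for it. Then $D_s$ is the completion of $K\otimes_\OO\OO H$ for the submultiplicative norm
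$$\Big\|\sum c_{m,i}\,(h_1-1)^{m_1}\cdots(h_d-1)^{m_d}\gamma_i\Big\|=\max\,|c_{m,i}|\,s^{m_1+\dots+m_d}.$$
We use two properties.
\begin{itemize}
\item[(D1)] The map $\OO H\to D_s$ is continuous, and $K[H]$ is dense in $D_s$.
\item[(D2)] A locally analytic function $H^{j+1}\to K$ extends to a continuous multilinear form on $D_s^{j+1}$ for all $s$ sufficiently close to $1$.
\end{itemize}
The second is Amice's theorem that the Mahler coefficients of a locally analytic function decay geometrically.

\subsection{Two integers attached to Lie algebras}

Write $\overline{\h}=\h\otimes\overline{\mathbb{Q}}_p$. For $\xi\in\overline{\h}{}^*$, let $d\xi\in\Lambda^2\overline{\h}{}^*$ be the form $d\xi(X,X')=-\xi([X,X'])$. We call $\h$ \emph{anisotropic} if it is reductive and $\ad X$ is semisimple for every $X\in\h$.

\begin{defn}\label{defn:r}
If $\h$ is anisotropic, set $r(\h)=1$. Otherwise, let $r(\h)$ be the least $r\geq1$ such that $\overline{\h}{}^*$ is spanned by elements $\xi$ satisfying $\xi\wedge(d\xi)^r=0$.
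\end{defn}

\begin{lem}\label{lem:r}
We have $r(\h)\leq\lceil\dim\h/2\rceil$ for $\h\neq0$. If $\h$ is reductive and $c\geq2$ bounds the dual Coxeter numbers of the simple factors of $\overline{\h}$, then $r(\h)\leq c-1$.
\end{lem}

\begin{proof}
The first claim holds because $\xi\wedge(d\xi)^r$ has degree $2r+1$. For the second, functionals vanishing on $[\overline{\h},\overline{\h}]$ have $d\xi=0$, so it is enough to treat a simple factor. Let $c^\vee$ be its dual Coxeter number and $\kappa$ its Killing form.

Take $\xi=\kappa(f,-)$ with $f$ in the minimal nilpotent orbit; such functionals span the dual of the factor. The radical of $d\xi$ is the centraliser of $f$, which has codimension $2c^\vee-2$ by \cite{wang}. Since $f=[t,f]$ for some $t$, the functional $\xi$ vanishes on this centraliser. So $\xi\wedge(d\xi)^{c^\vee-1}$ is a form of degree $2c^\vee-1$ on a space of dimension $2c^\vee-2$, and is zero.
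\end{proof}

A dual Coxeter number never exceeds the corresponding Coxeter number. If $\g$ is simple, then the simple factors of $\overline{\g}$ all have the same type, so $\cox(\g)>r(\g)$.

\begin{lem}\label{lem:cyclic}
Let $\g$ be a split semisimple Lie algebra over $K$. Each simple factor of $\g$ contains a non-zero semisimple element $x$ at which all homogeneous invariant polynomials on $\g$ of degree $1,\dots,\cox(\g)-1$ vanish.
\end{lem}

\begin{proof}
Let $x$ be the sum of root vectors for the simple roots and for the lowest root of the factor. This \emph{cyclic element} is semisimple by \cite[\S6]{kostant}. Let $c$ be the Coxeter number of the factor and $\zeta$ a primitive $c$-th root of unity. The lowest root has height $1-c$, so the element of the adjoint torus on which every simple root takes the value $\zeta$ sends $x$ to $\zeta x$. Hence a homogeneous invariant vanishes at $x$ unless its degree is divisible by $c$.
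\end{proof}

\subsection{Cochains}

For a $K$-algebra $A$, let $C^j(A)$ be the space of multilinear forms $\phi(a_0,\dots,a_j)$ on $A$ that are \emph{normalised}: they vanish if $a_i=1$ for some $i\geq1$. The Hochschild and Connes operators \cite[\S2.1]{loday} are
\begin{align*}
(b\phi)(a_0,\dots,a_{j+1})&=\sum_{i=0}^{j}(-1)^i\phi(a_0,\dots,a_ia_{i+1},\dots,a_{j+1})+(-1)^{j+1}\phi(a_{j+1}a_0,a_1,\dots,a_j),\\
(B\phi)(a_0,\dots,a_j)&=\sum_{i=0}^{j}(-1)^{ij}\phi(1,a_i,\dots,a_j,a_0,\dots,a_{i-1}).
\end{align*}
With $u$ a variable of degree $2$, the operator $b+uB$ is a differential on $C^\bullet(A)[u]$. Multiplication by $u$ is the periodicity operator.

\begin{defn}
A trace $\theta\in C^0(A)$ is \emph{$r$-nilpotent} if $u^r\theta$ is a coboundary. Equivalently, there are $\phi_j\in C^j(A)$, for $j=1,3,\dots,2r-1$, with
\begin{equation}\label{eqn:tower}
B\phi_1=\theta,\qquad b\phi_{2i-1}+B\phi_{2i+1}=0\quad(1\leq i<r),\qquad b\phi_{2r-1}=0.
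\end{equation}
\end{defn}

\begin{lem}\label{lem:pullback}
If $\theta$ is an $r$-nilpotent trace on $A$ and $\pi:A'\to M_n(A)$ is a $K$-algebra homomorphism, then $\theta\circ\tr\circ\,\pi$ is an $r$-nilpotent trace on $A'$.
\end{lem}

\begin{proof}
The map sending $\phi$ to the form $\sum\phi\big(\pi(a_0)_{i_0i_1},\pi(a_1)_{i_1i_2},\dots,\pi(a_j)_{i_ji_0}\big)$ preserves normalised cochains and commutes with $b$ and $B$.
\end{proof}

When $A=K[H]$, a cochain is a function on $H^{j+1}$, and it is convenient to write it in homogeneous coordinates:
$$c(h;g_0,\dots,g_j)=\phi\big(g_j^{-1}hg_0,\ g_0^{-1}g_1,\ \dots,\ g_{j-1}^{-1}g_j\big).$$
The functions $c$ so obtained are exactly those that vanish when two consecutive $g_i$ agree and are \emph{invariant}, in the sense that $c(khk^{-1};kg_0,\dots,kg_j)=c(h;g_0,\dots,g_j)$ for all $k\in H$. Substitution gives
\begin{align}
(bc)(h;g_0,\dots,g_{j+1})&=\sum_{i=0}^{j+1}(-1)^ic(h;g_0,\dots,\widehat{g_i},\dots,g_{j+1}),\label{eqn:b}\\
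(Bc)(h;g_0,\dots,g_j)&=\sum_{l=0}^{j}(-1)^{(l+1)j}c(h;g_l,\dots,g_j,hg_0,\dots,hg_l).\label{eqn:B}
\end{align}
We often omit $h$ from the notation.

\section{The nilpotence theorem}\label{sec:nilp}

\begin{setup}\label{setup}
The group $H$ is torsion-free, $r=r(\h)$, and $K$ is large enough to contain the coordinates of a spanning set as in Definition \ref{defn:r}. We fix an open normal subgroup $U$ of $H$ and put $Y=H\setminus U$.
\end{setup}

\textbf{Setup \ref{setup} is in force throughout this section. All functions and differential forms are $K$-valued and locally analytic.}

\subsection{Basic cochains and the Euler class}

Let $\mathcal{A}^j$ be the space of invariant functions $c(h;g_0,\dots,g_j)$ on $Y\times H^{j+1}$, not necessarily normalised. With the differential (\ref{eqn:b}) and the cup product
$$(c\cup c')(g_0,\dots,g_{i+j})=c(g_0,\dots,g_i)\,c'(g_i,\dots,g_{i+j}),$$
this is a differential graded algebra. Call $c$ \emph{basic} if it is unchanged when any one $g_i$ is replaced by $h^ag_i$ with $a\in\Zp$. The basic cochains form a differential graded subalgebra $\mathcal{B}^\bullet$.

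The group $\Zp^j$ acts on $Y\times H^j$ by $(h,(g_i))\mapsto(h,(h^{a_i}g_i))$. The action is free, and its orbit maps are immersions because $\log h\neq0$. So the quotient $M_j$ is a compact manifold, and $Y\times H^j\to M_j$ is a principal bundle \cite[Part II, Chapter IV, \S5]{serre}. Setting $g_0=1$ identifies $\mathcal{B}^j$ with the space of functions on $M_j$.

\begin{lem}\label{lem:nu}
There is $\nu\in\mathcal{A}^1$ with $\nu(h;h^ag_0,h^{a'}g_1)=\nu(h;g_0,g_1)+a'-a$ for all $a,a'\in\Zp$.
\end{lem}

\begin{proof}
The bundle $Y\times H\to M_1$ is trivial, since $M_1$ is a disjoint union of arbitrarily small open sets. Hence there is a function $\nu_0$ on $Y\times H$ with $\nu_0(h,h^ag)=\nu_0(h,g)+a$. Take $\nu(h;g_0,g_1)=\nu_0(g_0^{-1}hg_0,\,g_0^{-1}g_1)$.
\end{proof}

The cocycle $e=b\nu$ is basic. We call its class in $H^2(\mathcal{B}^\bullet)$ the \emph{Euler class}.

\subsection{A power of the Euler class vanishes}

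We will consider differential forms on $H$, in a variable $y$, that depend on the parameter $h\in Y$. The differential $d$ is taken in $y$ only. Such a form is \emph{invariant} if it is preserved by $(h,y)\mapsto(khk^{-1},ky)$ for all $k\in H$. Let $\iota$ be contraction with the vector field that generates the flow $y\mapsto h^ay$. Taking $k=h^a$ shows that $d\iota+\iota d=0$ on invariant forms.

\begin{lem}\label{lem:lambda}
There is an invariant $1$-form $\lambda$ with $\iota\lambda=1$ and $(d\lambda)^r=0$.
\end{lem}

\begin{proof}
Put $X=\Ad(y^{-1})\log h=\iota(y^{-1}dy)$. This is an invariant function of $(h,y)$, with values in the compact subset $\log Y$ of $\h\setminus\{0\}$. We may partition $\log Y$ into finitely many small open pieces and define $\lambda$ separately on their preimages. So we may assume that $X$ stays close to a given $X_0\neq0$.

Suppose first that $\h$ is not anisotropic. Choose $\xi$ with $\xi(X_0)\neq0$ and $\xi\wedge(d\xi)^r=0$, and set
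$$\lambda=\xi(y^{-1}dy)/\xi(X).$$
Then $\lambda$ is invariant and $\iota\lambda=1$, so $\iota\,d\lambda=0$. As $\lambda$ is a function times the left-invariant form $\xi$, we have $\lambda\wedge(d\lambda)^r=0$. Applying $\iota$ gives $(d\lambda)^r=0$.

Now suppose that $\h$ is anisotropic. Write $\h=\mathfrak{c}\oplus\mathfrak{m}$, where $\mathfrak{c}$ is the kernel and $\mathfrak{m}$ the image of $\ad X_0$. The algebra $\mathfrak{c}$ is reductive with $X_0$ in its centre, so there is $\xi\in\mathfrak{c}^*$ vanishing on $[\mathfrak{c},\mathfrak{c}]$ with $\xi(X_0)\neq0$. Apply the inverse function theorem to the map $\mathfrak{m}\times\mathfrak{c}\to\h$, $(Z,X')\mapsto\Ad(\exp Z)X'$. It gives an analytic $H$-valued function $\gamma(X)$ such that $X'=\Ad(\gamma(X))^{-1}X$ lies in $\mathfrak{c}$ and is close to $X_0$.

Put $z=y\gamma(X)$. Then $X'=\Ad(z^{-1})\log h$, so $dX'=-[z^{-1}dz,X']$. The operator $\ad X'$ preserves $\mathfrak{c}$ and $\mathfrak{m}$ and is invertible on $\mathfrak{m}$, so $z^{-1}dz$ takes values in $\mathfrak{c}$. It follows that $\xi(X')$ and $\xi(z^{-1}dz)$ are both closed. Finally $\iota(z^{-1}dz)=X'$, so $\lambda=\xi(z^{-1}dz)/\xi(X')$ is closed and invariant, with $\iota\lambda=1$.
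\end{proof}

\begin{propn}\label{propn:euler}
We have $[e]^r=0$ in $H^{2r}(\mathcal{B}^\bullet)$.
\end{propn}

\begin{proof}
Let $\widetilde{\mathcal{K}}^{j,l}$ be the space of $l$-forms in $y$ that depend on $(h;g_0,\dots,g_j)$ and are invariant under the simultaneous action of $H$ on all the variables. Give the total complex the differential $\mathbf{d}=b+(-1)^jd$ and the usual \v{C}ech--de Rham product. Let $\mathcal{K}$ be the subalgebra of forms that are basic in each $g_i$, preserved by $y\mapsto h^ay$, and killed by $\iota$. It is stable under $\mathbf{d}$, and contains $\mathcal{B}^\bullet$ as the functions independent of $y$.

We claim that $H^\bullet(\mathcal{B})\to H^\bullet(\mathcal{K})$ is injective. The complex $(\mathcal{K}^{j,\bullet},d)$ is the relative de Rham complex of the submersion $M_{j+1}\to M_j$. A closed relative form of positive degree has a primitive near each point, by termwise integration of power series. It therefore has a global primitive, as $M_{j+1}$ is compact and totally disconnected. So $\mathcal{K}$ is quasi-isomorphic to its subcomplex $\mathcal{Z}^\bullet$ of functions that are locally constant in $y$.

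By compactness, each such function is invariant under right translation of $y$ by some open subgroup. Averaging over $y\in H$ is thus a finite sum. It defines a chain map $\mathcal{Z}^\bullet\to\mathcal{B}^\bullet$ that is the identity on $\mathcal{B}^\bullet$, which proves the claim.

Now regard $\nu$ as an element of $\widetilde{\mathcal{K}}^{1,0}$ and $\lambda$ as an element of $\widetilde{\mathcal{K}}^{0,1}$. Define $\mu\in\widetilde{\mathcal{K}}^{0,0}$ by $\mu(g_0;y)=\nu(g_0,y)$, and put $\eta=\nu-\lambda+\mathbf{d}\mu$. The two components of $\eta$ are
$$\nu(g_0,g_1)+\nu(g_1,y)-\nu(g_0,y)=e(g_0,g_1,y)\qquad\text{and}\qquad d\mu-\lambda.$$
Both lie in $\mathcal{K}$: for the second, note that the substitutions $g_0\mapsto h^ag_0$ and $y\mapsto h^ay$ change $\mu$ by constants, and that $\iota\,d\mu=1=\iota\lambda$. Since $\mathbf{d}\eta=e-d\lambda$, we get $[e]^r=[(d\lambda)^r]=0$ in $H^\bullet(\mathcal{K})$, and hence in $H^\bullet(\mathcal{B})$.
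\end{proof}

\subsection{Class functions vanishing near the identity}

\begin{thm}\label{thm:nilp}
Let $\theta$ be a locally analytic class function on $H$ that vanishes on $U$. Then, for all $s$ sufficiently close to $1$, it extends to an $r$-nilpotent trace on $D_s$.
\end{thm}

\begin{proof}
Let $\Alt$ be antisymmetrisation in the variables $g_i$. It commutes with $b$, and is chain homotopic to the identity by a universal formula that only reorders and repeats the $g_i$. In particular it induces the identity on $H^\bullet(\mathcal{B})$. Put $c_0(h;g_0)=\theta(h)$, and define inductively
$$\psi_i=\Alt(\nu\cup c_i),\qquad c_{i+1}=b\psi_i=\Alt(e\cup c_i).$$
Each $c_i$ is an alternating basic cocycle of degree $2i$, with class $[e]^i[c_0]$. By Proposition \ref{propn:euler}, $c_r=b\beta$ for some basic $\beta$, which we may take to be alternating. Then $B\beta=0$, because each term of (\ref{eqn:B}) involves both $g_l$ and $hg_l$.

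We show that $B\psi_i=c_i$. Write $j=2i$, $c=c_i$ and $\psi=\psi_i$. As $c$ is alternating,
$$\psi(g_0,\dots,g_{j+1})=\frac{1}{(j+1)(j+2)}\sum_{m\neq m'}(-1)^m\,\nu(g_m,g_{m'})\,c(g_0,\dots,\widehat{g_m},\dots,g_{j+1}).$$
Replace $g_{j+1}$ by $hg_{j+1}$. By Lemma \ref{lem:nu} and the equation $bc=0$, the terms with $m'=j+1$ change by a total of $c(g_0,\dots,g_j)$. Those with $m=j+1$ change by a total of $(j+1)\,c(g_0,\dots,g_j)$, and the others do not change. Thus
$$\psi(g_0,\dots,g_j,hg_{j+1})=\psi(g_0,\dots,g_j,g_{j+1})+\frac{1}{j+1}\,c(g_0,\dots,g_j).$$
Apply this to each term of (\ref{eqn:B}). The function $\psi$ vanishes when its first and last arguments agree, $c$ is basic, and a cyclic permutation of $j+1$ letters is even. So each of the $j+1$ terms equals $c(g_0,\dots,g_j)/(j+1)$, as required.

Now put $\phi_{2i+1}=(-1)^i\psi_i$ for $i<r-1$, and $\phi_{2r-1}=(-1)^{r-1}(\psi_{r-1}-\beta)$. Extend these by zero to $h\in U$. They are alternating, hence normalised, and they satisfy (\ref{eqn:tower}) on $K[H]$. By (D2) they extend to $D_s$ for $s$ close to $1$, and by (D1) the identities persist there.
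\end{proof}

\section{Traces on enveloping algebras}\label{sec:env}

\textbf{In this section, $\g$ is a finite-dimensional Lie algebra over $K$, and $S$ is the algebra of polynomial functions on $\g$, with homogeneous components $S_m$.}

\subsection{A smaller complex}

Evaluation on tuples $(e^{Z_0},\dots,e^{Z_j})$ identifies $C^j(U(\g))$ with a space of formal power series on $\g^{j+1}$. So we may use homogeneous coordinates, and the formulae (\ref{eqn:b}) and (\ref{eqn:B}), with $h=e^X$ and the $g_i$ in the formal group $\exp\g$.

Let $\LL^j$ be the space of formal $j$-forms on $\exp\g$, in a variable $y$, that depend formally on $X\in\g$ and are invariant under $(X,y)\mapsto(\Ad(k)X,ky)$. As before, let $d$ be the differential in $y$, and $\iota$ contraction with the generator of $y\mapsto e^{aX}y$. We have $d\iota+\iota d=0$ and $\iota^2=0$. Restriction to $y=1$ gives
$$\LL^j=\prod_{m\geq0}\Lambda^j\g^*\otimes S_m.$$
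Here $d$ is the Chevalley--Eilenberg differential with coefficients in the $S_m$, and $\iota$ is contraction with $X$, which raises $m$ by $1$.

\begin{lem}\label{lem:kassel}
There is a quasi-isomorphism $\Phi:(\LL^\bullet,d)\to(C^\bullet(U(\g)),b)$ with $\Phi\iota=B\Phi$, which in degree $0$ sends a power series $f$ to the functional $e^X\mapsto f(X)$.
\end{lem}

\begin{proof}
Let $(t_0,\dots,t_j)$ be barycentric coordinates on the simplex $\Delta^j$, oriented by the order of its vertices, and put $\tau_i=t_0+\dots+t_{i-1}$. Given $(e^X;g_0,\dots,g_j)$, define a step function by $g(\tau)=g_i$ for $\tau_i\leq\tau<\tau_{i+1}$, and extend it by $g(\tau+1)=e^Xg(\tau)$. The path $e^{-\tau X}g(\tau)$ then has period $1$. Let $\sigma=\sigma(t)$ be its centre of mass, defined by
$$\int_0^1\log\big(\sigma^{-1}e^{-\tau X}g(\tau)\big)\,d\tau=0.$$
This equation reads $\log\sigma=\sum t_i\log g_i-X/2+(\text{terms of higher order})$. So it has a unique solution $\log\sigma$, which is a Lie series in $X$ and the $\log g_i$ with coefficients in $\mathbb{Q}[t]$. All integrals in this proof are integrals of polynomials with rational coefficients, so the usual rules of calculus apply to them. Define
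$$(\Phi\omega)(e^X;g_0,\dots,g_j)=\int_{\Delta^j}\sigma^*\omega.$$
By uniqueness, $\sigma$ is equivariant, so $\Phi\omega$ is invariant. If $g_{i-1}=g_i$, then $\sigma$ does not depend on $\tau_i$, so $\Phi\omega$ is normalised. On the face $t_i=0$ we obtain the centre of mass for the tuple with $g_i$ omitted, so Stokes's theorem gives $\Phi d=b\Phi$. For $j=0$ we have $\sigma=e^{-X/2}g_0$, which gives the stated formula in degree $0$.

For $\tau_l\leq a\leq\tau_{l+1}$, the function $\tau\mapsto g(\tau+a)$ is the step function of the tuple $(g_l,\dots,g_j,e^Xg_0,\dots,e^Xg_l)$ with jumps at
$$\tau_{l+1}-a,\ \dots,\ \tau_j-a,\ 1-a,\ 1+\tau_1-a,\ \dots,\ 1+\tau_l-a.$$
By periodicity, its centre of mass is $e^{aX}\sigma$. The displayed coordinates map the region $\tau_l\leq a\leq\tau_{l+1}$ of $[0,1]\times\Delta^j$ affinely onto $\Delta^{j+1}$, multiplying orientations by $(-1)^{(l+1)j}$. This is the sign in (\ref{eqn:B}). So, for $\omega\in\LL^{j+1}$,
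$$B\Phi\omega=\int_{[0,1]\times\Delta^j}(e^{aX}\sigma)^*\omega=\int_{[0,1]\times\Delta^j}da\wedge\sigma^*(\iota\omega)=\Phi\iota\omega,$$
where the middle equality uses the invariance of $\omega$ under $y\mapsto e^{aX}y$.

Finally, filter both complexes by order of vanishing, giving $\Lambda^j\g^*\otimes S_m$ order $j+m$. The associated graded complexes are those of $\g$ with the zero bracket. The associated graded map sends $\xi_1\wedge\dots\wedge\xi_j\otimes f$ to
$$\frac{1}{j!}\,f(Z_0+\dots+Z_j)\det\big(\xi_i(Z_{i'})\big)_{1\leq i,i'\leq j}.$$
This is the transpose of the Hochschild--Kostant--Rosenberg map for the polynomial ring $\mathrm{Sym}(\g)$, which is a quasi-isomorphism in characteristic zero \cite[\S3.2]{loday}. Both filtrations are complete, so $\Phi$ is a quasi-isomorphism.
\end{proof}

\subsection{Nilpotent traces}

\begin{propn}\label{propn:vanish}
Suppose that $\g$ is semisimple, and let $\theta$ be an $r$-nilpotent trace on $U(\g)$. Let $x\in\g$ be a common zero of the homogeneous invariant polynomials of degree $1,\dots,r$. Then $\theta(x^m)=0$ for all $m\geq0$.
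\end{propn}

\begin{proof}
Put $f(X)=\sum_m\theta(X^m)/m!\in\LL^0$, so that $\Phi f=\theta$. The filtration by powers of $u$ is finite in each degree. So Lemma \ref{lem:kassel} gives a quasi-isomorphism
$$(\LL^\bullet[u],\,d+u\iota)\to(C^\bullet(U(\g))[u],\,b+uB),$$
and $u^rf$ is a coboundary in $\LL^\bullet[u]$.

Let $\overline{S}$ be the quotient of $S$ by the ideal generated by the homogeneous invariants of degree $1,\dots,r$, and put $\overline{\LL}{}^j=\prod_m\Lambda^j\g^*\otimes\overline{S}_m$. Both $d$ and $\iota$ are linear over the invariants, so they act on $\overline{\LL}$. It is enough to show that $f$ maps to zero in $\overline{\LL}{}^0$. By complete reducibility and Whitehead's lemma,
\begin{equation}\label{eqn:whitehead}
H^j(\g,\overline{S}_m)=H^j(\g,K)\otimes\overline{S}{}_m^{\,\g},\qquad\text{and}\qquad\overline{S}{}_m^{\,\g}=0\quad\text{for }1\leq m\leq r.
\end{equation}

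Let $z_0\in\Lambda^j\g^*$ be closed, with $j\leq2r-1$. We extend it to a cocycle $\widetilde{z}_0=\sum u^iz_i$ of $\overline{\LL}[u]$, with $z_i\in\Lambda^{j-2i}\g^*\otimes\overline{S}_i$, by solving $dz_i=-\iota z_{i-1}$ successively. The right-hand side is closed and lies in $\Lambda^{j-2i+1}\g^*\otimes\overline{S}_i$. If $i\leq r$, it is exact by (\ref{eqn:whitehead}). If $i>r$, it is zero because $j-2i+1<0$. So the extension exists.

Now suppose that $(d+u\iota)\omega=u^rf$ in $\overline{\LL}[u]$, with $\omega$ of total degree $2r-1$. If $\omega\neq0$, let $u^i\omega'$ be its term of lowest order in $u$. Then $i<r$, so $d\omega'=0$. By (\ref{eqn:whitehead}),
$$\omega'=\sum_\ell f_\ell z_\ell+d\eta,$$
a finite sum in which the $f_\ell$ are invariant power series and the $z_\ell$ are closed forms with constant coefficients. Subtract from $\omega$ the cocycle $u^i\big(\sum_\ell f_\ell\widetilde{z}_\ell+(d+u\iota)\eta\big)$. This removes the term of order $i$ and does not change $(d+u\iota)\omega$. After at most $r$ steps we reach $\omega=0$, so $f=0$ in $\overline{\LL}{}^0$.
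\end{proof}

\section{Homomorphisms between Iwasawa algebras}

\textbf{From now on, $\g$ is again the $\Qp$-Lie algebra of $G$. In \S\S4.1--4.2 it is semisimple, $H$ is torsion-free, and $\cox(\g)>r=r(\h)$.}

\subsection{Finiteness at each level}

\textit{Proof of Theorem D.} Put $P=H/U$, and choose $K$ as in Setup \ref{setup} and large enough to split $\g$. Write $\rho_P$ for the representation of $G$ on $K[P]^n$ obtained from $\rho$.

Let $\theta$ be the class function on $H$ equal to $0$ on $U$ and to $-|P|$ elsewhere. This is the regular character of $P$ minus $|P|$ times the trivial character. Choose $s$ so close to $1$ that $\theta$ is an $r$-nilpotent trace on $D_s$, by Theorem \ref{thm:nilp}, and that $K[H]\to K[P]$ extends continuously to $D_s$, by (D2). For $a\in M_n(D_s)$ we then have
\begin{equation}\label{eqn:theta}
\theta(\tr a)=\tr\big(a\mid K[P]^n\big)-|P|\,\tr\varepsilon(a).
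\end{equation}

By (D1), $\rho$ defines a continuous homomorphism from $G$ to the Banach Lie group $GL_n(D_s)$. Such a homomorphism is analytic \cite[Chapter III, \S8.1]{bourbaki}; explicitly, on a small uniform subgroup with ordered basis $(g_i)$, it sends $\prod g_i^{a_i}$ to $\prod\exp(a_i\log\rho(g_i))$. Its derivative extends to an algebra homomorphism
$$\pi:U(\g\otimes K)\to M_n(D_s).$$
The action of $\pi(\g)$ on $K[P]^n$ is the derivative $d\rho_P$. Also $\varepsilon\pi(\g)=0$, since $\varepsilon\rho$ has finite image.

By Lemma \ref{lem:pullback}, the trace $\theta\circ\tr\circ\,\pi$ is $r$-nilpotent. Let $x$ be the element provided by Lemma \ref{lem:cyclic} in some simple factor of $\g\otimes K$. As $r<\cox(\g)$, Proposition \ref{propn:vanish} applies to $x$. Together with (\ref{eqn:theta}), it gives
$$\tr\big(d\rho_P(x)^m\big)=0\qquad\text{for all }m\geq1.$$
So $d\rho_P(x)$ is nilpotent. It is also semisimple, because $x$ is a semisimple element of a semisimple Lie algebra. Hence $d\rho_P(x)=0$, and $d\rho_P$ kills the simple factor containing $x$. The factor was arbitrary, so $d\rho_P=0$ and $\rho_P$ has open kernel.\qed

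\subsection{Passing to the limit}

The next lemma is Weiss's application of his theorem. We include the short deduction.

\begin{lem}\label{lem:weiss}
Let $P$ be a finite $p$-group, and $\Gamma$ a finite subgroup of the kernel of $\varepsilon:GL_n(\OO P)\to GL_n(\OO)$. Then $\Gamma$ is conjugate in $GL_n(\OO P)$ to a group of diagonal matrices with entries in $P$.
\end{lem}

\begin{proof}
The kernel of $\varepsilon$ is a pro-$p$ group, so $\Pi=\Gamma\times P$ is a finite $p$-group. Let it act on the lattice $M=(\OO P)^n$ of column vectors by $(\gamma,h)m=\gamma mh^{-1}$. Then $M$ is free over $\OO P$, and $\Pi$ acts trivially on $M^P\cong\OO^n$. By Weiss's theorem, $M$ has an $\OO$-basis permuted by $\Pi$.

The sums over the $P$-orbits of this basis form a basis of $M^P$. So there are $n$ orbits, each of size $|P|$, and each is preserved by $\Gamma$. Choose representatives $m_1,\dots,m_n$. They form an $\OO P$-basis of $M$, and $\gamma m_i\in m_iP$ for all $\gamma\in\Gamma$. Conjugation by the matrix with columns $m_i$ gives the result.
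\end{proof}

\textit{Proof of Theorem C.} For each open normal subgroup $U$ of $H$, let $W_U$ be the set of $w\in GL_n(\OO H)$ such that the image of $w^{-1}\rho(G_0)w$ in $GL_n(\OO[H/U])$ consists of diagonal matrices with entries in $H/U$.

This set is closed. It is non-empty by Theorem D and Lemma \ref{lem:weiss}, since $GL_n(\OO H)\to GL_n(\OO[H/U])$ is surjective. Also $W_{U'}\subseteq W_U$ whenever $U'\subseteq U$. By compactness, some $w$ lies in every $W_U$. The matrices $w^{-1}\rho(g)w$, for $g\in G_0$, are then diagonal with entries in $\varprojlim H/U=H$. These entries are the required homomorphisms $\alpha_i$.\qed

\textit{Proof of Theorem B.} By Lemma \ref{lem:cts}, $\varphi$ is continuous. The character $\chi=\varepsilon\varphi|_G$ has finite order because $\g=[\g,\g]$. Applying Theorem C with $n=1$ to the homomorphism $g\mapsto\chi(g)^{-1}\varphi(g)$, for which $G_0=G$, gives $\alpha$ and $w$.

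Thus $\varphi$ is the composite of four maps: the automorphism $g\mapsto\chi(g)g$ of $\OO G$, the surjection onto $\OO[[G/\ker\alpha]]$, the embedding of this ring in $\OO H$ induced by $\alpha$, and an inner automorphism. The description of $\ker\varphi$ follows. In particular $\varphi$ is injective if and only if $\alpha$ is. Conversely, a closed embedding $G\to H$ induces an embedding $\OO G\to\OO H$.\qed

\subsection{Groups with simple Lie algebra}

If $\g$ is simple and $H$ is torsion-free, then a continuous homomorphism $\alpha:G\to H$ is either trivial or has injective derivative. Indeed, if $d\alpha$ is not injective then it is zero, and $\alpha(G)$ is a finite subgroup of $H$.

\textit{Proof of Theorem A.} Let $\varphi$ be an endomorphism of $\OO G$. We have $\cox(\g)>r(\g)$ by Lemma \ref{lem:r}, so Theorem B applies with $H=G$. If $\alpha$ is trivial, then $\varphi$ has image $\OO$.

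Otherwise $d\alpha$ is an automorphism of $\g$, and $\ker\alpha$ is finite, hence trivial. As $d\alpha$ preserves the Killing form, its determinant is $\pm1$. Comparing Haar measures gives $[G:\alpha(G)]=|\det d\alpha|_p^{-1}=1$. So $\alpha$ is an automorphism of $G$, and $\varphi$ is an automorphism of $\OO G$.\qed

\textit{Proof of Theorem E.} In each case $\g$ is simple over $\Qp$ with $\cox(\g)=n$, and $r(\h)\leq n-1$ by Lemma \ref{lem:r}. By Theorem B, it is enough to show that $\g$ does not embed in $\h$. In case (i), we have $\dim\g>\dim[\h,\h]$. In case (ii), the two Lie algebras have the same dimension, and exactly one of them contains a non-zero ad-nilpotent element.\qed

\end{document}
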